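\documentclass[leqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cD{\mathcal D}
\newcommand\tF{\widetilde F}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\rk{\operatorname{rk}}
\newcommand\Cliff{\operatorname{Cliff}}

\begin{document}
\title{Butler's conjecture below the canonical slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Butler's conjecture concerns a general coherent system $[\cO_C\otimes V\to E]$, with $E$ semistable and $\dim V>\rk E$, on a general curve of genus $g\ge3$. It asserts that $V$ generates $E$ and that the kernel is stable. In arbitrary rank, Feyzbakhsh, Novik and Ortega proved this for $g\ge8$ and $\mu(E)>2g-2$.

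We prove it in every genus $g\ge3$ when $E$ is a general stable bundle, with no restriction on the slope. We also prove it for the whole moduli space when $\mu(E)>\mu_g$, where $\mu_g=g-1+\sqrt{(g-1)(g-5)}$ for $g\ge5$ and $\mu_g=2g-2$ for $g=3,4$. This threshold is optimal for $g\le6$. For $\mu(E)>2g-2$, the conclusion holds on every curve of Clifford index at least two.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{coherent system} of class $(r,d,n)$ on a smooth complex projective curve $C$ is an evaluation map
\[
T=\bigl[\cO_C\otimes V\xrightarrow{\ \varphi\ }E\bigr],
\]
where $E$ is a vector bundle of rank $r$ and degree $d$, and $V\subset H^0(E)$ has dimension $n$. We call $T$ \emph{stable} if $E$ is semistable and every nonzero proper subbundle $E'$ of slope $\mu(E)$ satisfies
\begin{equation}\label{eq:stable}
\frac{\dim\bigl(V\cap H^0(E')\bigr)}{\rk E'}<\frac nr.
\end{equation}
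Let $M_\infty(r,d,n)$ be the moduli space of stable systems. We use the form of Butler's conjecture \cite{But97} given in \cite{FNO}: on a general curve of genus $g\ge3$, and for $n>r$, a general member of $M_\infty(r,d,n)$ has $\varphi$ surjective and $\ker\varphi$ stable.

Feyzbakhsh, Novik and Ortega \cite{FNO} proved this for $g\ge8$ when $r=1$ or $d/r>2g-2$, by working with curves on K3 surfaces. In this paper we remove the restriction on the genus and go below the slope $2g-2$ in arbitrary rank. Put
\[
\mu_g=\begin{cases}2g-2,&g=3,4,\\[2pt] g-1+\sqrt{(g-1)(g-5)},&g\ge5.\end{cases}
\]

\begin{Thm}\label{thm-main}
Fix a class $(r,d,n)$ with $n>r>0$, and let $C$ be a general curve of genus $g\ge3$.
\begin{enumerate}
\item[(a)] Suppose that $n\le d-r(g-1)$. If $E$ is a general stable bundle of rank $r$ and degree $d$, and $V\subset H^0(E)$ is a general subspace of dimension $n$, then $\varphi$ is surjective and $\ker\varphi$ is stable.
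\item[(b)] Suppose that $d/r>\mu_g$. If $M_\infty(r,d,n)$ is nonempty, then it is smooth and irreducible, and its general member has $\varphi$ surjective and $\ker\varphi$ stable.
\end{enumerate}
\end{Thm}

A general stable bundle has $\max\{0,d-r(g-1)\}$ independent sections. Part (a) therefore covers every class that occurs on a general stable bundle, and it reaches all slopes greater than $g$. Part (b) places no upper bound on $n$. Since $\mu_g<2g-4$ for $g\ge5$, it includes systems supported on proper Brill--Noether loci.

In the slope range of \cite{FNO}, generality of the curve can be replaced by an explicit condition. Call $C$ \emph{admissible} if it is non-hyperelliptic of genus $3$ or $4$, or if $g\ge5$ and $\Cliff(C)\ge2$. By \cite{Laz}, this includes every smooth curve of genus $g\ge3$ that generates the Picard group of a K3 surface.

\begin{Thm}\label{thm-every}
If $n>r>0$ and $d/r>2g-2$, then the conclusion of Theorem~\ref{thm-main}(b) holds on every admissible curve.
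\end{Thm}

This fails on hyperelliptic curves and on trigonal curves of genus $g\ge5$; see Remark~\ref{rem:gonal}. In low genus the constant in Theorem~\ref{thm-main}(b) is exact. In particular, the precise threshold for Butler's conjecture in genus six is $5+\sqrt5$.

\begin{Thm}\label{thm-sharp}
Let $3\le g\le6$ and $\varepsilon>0$. There is a class with $n>r$ and $d/r>\mu_g-\varepsilon$ such that, on a general curve of genus $g$, some nonempty open subset of $M_\infty(r,d,n)$ contains no generated system with stable kernel.
\end{Thm}

We do not know whether $\mu_g$ is optimal for $g\ge7$. For $d/r\le\mu_g$, Theorem~\ref{thm-main}(a) makes no claim about components of $M_\infty(r,d,n)$ on which $H^1(E)$ never vanishes.

Dualizing the kernels in part (a) gives an existence theorem for stable bundles. For slopes between $1$ and $2$ the bound is Mercat's \cite{Mer99}, and for $n=R+1$ it appears in \cite[Corollary~1.2]{FNO}.

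\begin{Cor}\label{cor:bundles}
A general curve of genus $g\ge3$ carries a stable bundle of rank $R\ge1$ and degree $d$, generated by $n$ independent sections, whenever
\[
R<n\le R+\frac{d-R}{g}.
\]
\end{Cor}

\subsection{Strategy of the proof}

We first bound the sections of semistable bundles on an admissible curve by a convex function compatible with both Serre duality and the dual span construction. It is the maximum of a line and a parabola, which meet at $\mu_g$ when $g\ge5$. Beyond this slope, coherent systems are unobstructed and their moduli space is irreducible.

If the conjecture fails, a subbundle of maximal slope in the kernel follows every first-order deformation of a general system. This gives an inequality between two spaces of sections. For $d/r>2g-2$ it contradicts our section bound, which proves Theorem~\ref{thm-every} without wall-crossing. For smaller slopes we test the same inequality on a bielliptic curve, where the cohomology can be computed on the elliptic quotient. This proves Theorem~\ref{thm-main}(b).

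Part (a) follows by induction on the genus. We attach an elliptic curve at $\lceil n/r\rceil$ points, and the cases where this is impossible are covered by the results already obtained.

\subsection{Related work}

Butler \cite{But94} treated $V=H^0(E)$ with $\mu(E)\ge2g$. In rank one, semistability of the kernel on a general curve is due to Bhosle, Brambila-Paz and Newstead \cite{BBN}, and stability to Farkas and Larson \cite{FL}; see also \cite{BN}. Results in rank two with four or five sections appear in \cite{BMNO,CH}, and \cite{New} surveys the problem. The closest result in arbitrary rank is \cite{FNO}, from which we take the plan of comparing the deformations of a system with those of a destabilizing subobject.

Our section bound builds on the Clifford theorems of Re \cite{Re} and Mercat \cite{Mer02}. A similar quadratic bound for K3 curves was found by Feyzbakhsh and Li \cite{FLi}. The proof of irreducibility adapts Mukai's connectedness argument, as presented in \cite{KLS}, and one step in Section~\ref{sec:high} follows Schofield's use of the Euler form \cite{Sch}. Bielliptic curves were used in higher rank Brill--Noether theory by Ballico \cite{Bal}. Our induction is modelled on the attachment of elliptic curves in projective space, as in \cite{FL}.

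\section{Sections of semistable bundles and the moduli space}\label{sec:prelim}

We write $\mu^+$ and $\mu^-$ for the largest and smallest Harder--Narasimhan (HN) slopes. Tensor products and finite pull-backs of semistable bundles are semistable. Bundles of fixed rank and degree form an irreducible stack. Its general member is stable if $g\ge2$, and satisfies $h^0\cdot h^1=0$, as one sees from a sum of general line bundles of nearly equal degrees.

For a system $T$ of class $(r,d,n)$, put $M_T=\ker\varphi$ and $\mu=d/r$. If $n>r$, we also put
\[
m=n-r,\qquad u=d/m.
\]
The groups $\Ext^i(T,T')$ vanish for $i>2$, and by \cite{He} (see also \cite[\S3]{BGMN})
\begin{equation}\label{eq:ext}
\Ext^2(T,T')\cong\Ext^1(M_T,E'),\qquad
\chi(T,T')=\chi(E^\vee\otimes E')+n\bigl(n'-\chi(E')\bigr).
\end{equation}
If $\Ext^2(T,T)=0$, the stack of systems is smooth of dimension $-\chi(T,T)$ at $T$.

We call a system with $n>r$ \emph{good} if $E$ is semistable, $\varphi$ is surjective and $M_T$ is stable. This condition is open. A good system is stable. Indeed, a subbundle of rank $r'<r$ violating \eqref{eq:stable} would give a subsheaf of $M_T$ of rank at least $mr'/r$ and degree at least $-dr'/r$.

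\subsection{Leading subbundles}

Suppose that $E$ is semistable and $M_T\ne0$. A \emph{leading subbundle} for $T$ is a stable subbundle $N\subset M_T$ of slope $\mu^+(M_T)$. As in \cite{But94}, let $W\subset V$ be the smallest subspace with $N\subset\cO_C\otimes W$. We write
\[
G=N^\vee,\qquad m_1=\rk G,\qquad e=\deg G,\qquad u_1=e/m_1,
\]
\[
F=(\cO_C\otimes W)/N,\qquad \tF=(\cO_C\otimes V)/N\cong F\oplus(\cO_C\otimes V/W).
\]

\begin{Lem}\label{lem:leading}
With this notation:
\begin{enumerate}
\item[(a)] $e>0$, and $W^\vee$ is a subspace of $H^0(G)$ generating $G$ with kernel $F^\vee$.
\item[(b)] All HN slopes of $\ker(F\to E)$ are negative, and $0<\mu^-(F)\le\mu^+(F)\le\mu$.
\item[(c)] If $n>r$, then $u_1\le u$ and $e\le d$. Moreover, $e=d$ only if $T$ is good.
\end{enumerate}
\end{Lem}

\begin{proof}
A subbundle of degree zero in a trivial bundle is trivial, and $H^0(M_T)=0$. Hence $e>0$. Minimality of $W$ says that $W^\vee\to H^0(G)$ is injective, that is, $H^0(F^\vee)=0$. Since $F$ is generated, it follows that $\mu^-(F)>0$. The kernel of $F\to E$ lies in $M_T/N$, whose HN slopes are at most $-u_1$. This proves (a) and (b).

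The image of $\varphi$ has degree at most $d$, with equality only if it is $E$. Thus $\deg M_T\ge-d$ and $\rk M_T\ge m$. Also $\deg(M_T/N)<0$ unless $N=M_T$. These facts give (c).
\end{proof}

\subsection{A bound on sections}

For the rest of this section, $C$ is admissible. We use the following consequences of \cite{Re,Mer02}; see \cite[Propositions~2.6 and~3.5]{LN}. If $E$ is semistable of rank $r$ and degree $d\le r(g-1)$, and $h^0(E)\ge2r$, then
\begin{equation}\label{eq:clifford}
h^0(E)\le\frac{d+r}2,\qquad\text{and}\qquad h^0(E)\le\frac d2\ \text{ if }g\ge5.
\end{equation}
Put $q=4(g-1)$ and, for $t\ge0$,
\[
\gamma(t)=\max\Bigl\{1+\frac{t^2}{q},\ \frac t2\Bigr\}.
\]
This function is convex and increasing, with $\gamma(0)=1$. It has two symmetries. First, $\gamma(2g-2-t)=\gamma(t)+g-1-t$. Second,
\begin{equation}\label{eq:symmetry}
n>r\,\gamma(d/r)\quad\Longleftrightarrow\quad q\,r(n-r)>d^2\ \text{ and }\ 2n>d,
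\end{equation}
and the right-hand side is unchanged when $r$ is replaced by $n-r$.

\begin{Prop}\label{prop:gamma}
Let $E$ be semistable of slope $\mu\ge0$, with $\mu\ne3$ if $g=4$. Then $h^0(E)\le\gamma(\mu)\rk E$.
\end{Prop}

\begin{proof}
Take a counterexample of minimal rank $r$. Since $\gamma(t)\ge t-g+1$, we have $\mu\le2g-2$. By Serre duality we may assume $\mu\le g-1$. Let $T$ be the system with $V=H^0(E)$. Then $n>r$, and \eqref{eq:clifford} gives $n<2r$.

The image of $\varphi$ has $n$ sections and HN slopes in $[0,\mu]$. By minimality of $r$, it has rank $r$. Hence $\rk M_T=n-r<r$. Choose a leading subbundle, and put $a=\rk F$, $k=\dim W=a+m_1$ and $t=e/a$. By Lemma~\ref{lem:leading}, $0<t\le\mu$, and convexity gives
\[
\frac ka=1+\frac t{u_1}\ge1+\frac tu>1+t\,\frac{\gamma(\mu)-1}{\mu}\ge\gamma(t).
\]
By \eqref{eq:symmetry}, $h^0(G)\ge k>m_1\gamma(u_1)$. Since $m_1<r$, this contradicts minimality unless $g=4$ and $u_1=3$. In that case $k/m_1=1+3/t>2$, contrary to \eqref{eq:clifford}.
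\end{proof}

Put $\nu_g=2\mu_g/(\mu_g-2)$, so that $\nu_3=4$ and $\nu_4=3$. For $g\ge5$, the numbers $\nu_g\le4$ and $\mu_g$ are the roots of $t^2-(2g-2)t+q$. Define
\[
I_3=(0,\infty),\qquad I_4=(0,3)\cup[4,\infty),\qquad I_g=(0,\nu_g)\cup(\mu_g,\infty)\quad(g\ge5).
\]
For $t\in I_g$ we have $t+q/t>2g-2$, and hence $\gamma(t)=1+t^2/q$.

\begin{Cor}\label{cor:kernel}
Let $T$ be a system with $E$ semistable of slope $\mu>0$ and $M_T\ne0$. Assume $\mu\in I_4$ if $g=4$. Then $\mu^+(M_T)\le-\mu/(\gamma(\mu)-1)$. In particular, if $\mu\in I_g$, then
\begin{equation}\label{eq:negative}
\mu^+(M_T)<\mu-(2g-2).
\end{equation}
\end{Cor}

\begin{proof}
Put $c=(\gamma(\mu)-1)/\mu$ and choose a leading subbundle. By Proposition~\ref{prop:gamma} and convexity, each HN factor $A$ of $F$ satisfies $h^0(A)\le\rk A+c\deg A$. If $g=4$ and $\mu(A)=3$, this follows instead from \eqref{eq:clifford}, since then $\mu\ge4$ and $c\ge1/3$. Summing gives $m_1=\dim W-\rk F\le ce$. For $\mu\in I_g$ we have $1/c=q/\mu>2g-2-\mu$.
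\end{proof}

\subsection{Irreducibility}

\begin{Prop}\label{prop:irreducible}
Let $v=(r,d,n)$ with $n>r$ and $d/r\in I_g$. If $M_\infty(v)$ is nonempty, then it is smooth and irreducible.
\end{Prop}

\begin{proof}
Define semistable systems by allowing equality in \eqref{eq:stable}. Those with class proportional to $v$ form an abelian category $\mathcal A$. Those of class $v$ form a stack $[R/\mathrm{GL}_k]$, where $R$ has a projective GIT quotient \cite{KN}. By \eqref{eq:ext} and \eqref{eq:negative}, $\Ext^2$ vanishes between objects of $\mathcal A$. Thus $R$ and $M_\infty(v)$ are smooth.

We remove strictly semistable points by a framing, as is done for quivers in \cite{ER}. Let $\mathcal V$ be the bundle on $R$ with fibre $V$, and let $\mathbb P(\mathcal V)$ be its bundle of lines $\ell\subset V$. Let $P$ be the relative GIT quotient of $\mathbb P(\mathcal V)$ over $R/\!/\mathrm{GL}_k$, for the linearization $\cO(n)\otimes\det\mathcal V$. One-parameter subgroups having a limit at $T\in R$ correspond to weighted filtrations of $T$ in $\mathcal A$. A step $T'\subset T$ contributes a positive multiple of $n'/n-\dim(\ell\cap V')$ to the Hilbert--Mumford weight of $(T,\ell)$. So semistability and stability of $(T,\ell)$ both mean that
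\begin{equation}\label{eq:framed}
\ell\text{ lies in no proper subobject of }T\text{ in }\mathcal A.
\end{equation}
A nonzero morphism $T\to T'$ between two such pairs, sending $\ell$ into $\ell'$, is an isomorphism. Indeed, its kernel does not contain $\ell$, so its image contains $\ell'$. In particular, the automorphisms of a pair are scalars, and they act on $\ell$ with weight one. Therefore $P$ is smooth and projective of dimension $\beta=n-\chi(v,v)$, and it carries a universal family.

Let $P_0$ be a connected component of $P$, and let $x=(T,\ell)\in P$. As $(T',\ell')$ varies in $P_0$, the complexes
\[
\operatorname{Cone}\bigl(R\Hom(T,T')\to\Hom(\ell,V'/\ell')\bigr)[-1]
\]
have cohomology in degrees $0$ and $1$, and Euler characteristic $1-\beta$. They are represented by a map of vector bundles $A^0\to A^1$ on $P_0$ with $\rk A^1-\rk A^0=\beta-1$. This map fails to be injective on a fibre exactly when $(T',\ell')=x$. By Porteous' formula \cite[Theorem~14.4]{Ful}, the degree of $c_\beta(A^1-A^0)$ is positive if $x\in P_0$ and zero otherwise. By Grothendieck--Riemann--Roch, this degree does not depend on $x$. Hence $P=P_0$ is irreducible. Finally, \eqref{eq:framed} holds for every $\ell$ when $T$ is stable, so an open subset of $P$ maps onto $M_\infty(v)$.
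\end{proof}

\section{The high-slope range on admissible curves}\label{sec:high}

The goal of this section is the following statement. Together with Proposition~\ref{prop:irreducible}, it proves Theorem~\ref{thm-every}.

\begin{Thm}\label{thm:direct}
Let $C$ be admissible, $n>r$ and $\mu>\mu_g$. Suppose that $\mu>2g-2$ or $u<\nu_g$. Then good systems are dense in $M_\infty(r,d,n)$.
\end{Thm}

\subsection{Deforming a leading subbundle}

The next two lemmas hold on any smooth curve of genus $g\ge2$.

\begin{Lem}\label{lem:deform}
Let $\cS$ be an open substack of the stack of systems of class $(r,d,n)$, with $n>r$, on which $E$ is semistable and \eqref{eq:negative} holds. If $\cS$ contains no good system, then the systems having a leading subbundle with
\begin{equation}\label{eq:key}
0<e<d,\qquad e\le m_1u,\qquad h^0(G\otimes\tF)\ge\chi(G\otimes E)
\end{equation}
are dense in $\cS$.
\end{Lem}

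\begin{proof}
The first two conditions hold for every leading subbundle, by Lemma~\ref{lem:leading}. The stack $\cS$ is smooth by \eqref{eq:ext}. Pass to a smooth chart $S$ of the frame bundle of $V$. Then $V$ is a fixed vector space, and every first-order deformation of $(E,\varphi)$ comes from a tangent vector to $S$.

The pairs $(T,N)$ with $N$ leading form a constructible set in finitely many Quot schemes of $\cO_C\otimes V$ over $S$, and this set maps onto $S$. By generic smoothness, a general $T$ has a leading subbundle $N$ with the following property: for every first-order deformation $\varphi_\epsilon$ of $\varphi$, some first-order deformation of $N\subset\cO_C\otimes V$ is killed by $\varphi_\epsilon$.

The restriction of $\varphi_\epsilon$ to $M_T$ has the form $\epsilon\alpha$ with $\alpha\in\Hom(M_T,E)$. The property above says that $\alpha|_N$ lifts to $\Hom(N,\tF)$.

Every $\alpha$ arises in this way. To see this, cover $C$ by affine open sets $U_1,U_2$ whose intersection avoids the torsion of $\operatorname{coker}\varphi$. Extend $\alpha$ to maps $\alpha_i\colon\cO_{U_i}\otimes V\to E|_{U_i}$. On $U_1\cap U_2$ the image of $\varphi$ is a direct summand, so $\alpha_1-\alpha_2=\theta\varphi$ for an endomorphism $\theta$ of $E|_{U_1\cap U_2}$. Now glue the maps $\varphi+\epsilon\alpha_i$ by $1+\epsilon\theta$.

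By \eqref{eq:negative}, $\Ext^1(M_T/N,E)=0$, so $\Hom(M_T,E)\to\Hom(N,E)$ is surjective. Therefore $\Hom(N,\tF)\to\Hom(N,E)$ is surjective, which gives the last condition.
\end{proof}

\begin{Lem}\label{lem:factor}
Let $G$ be semistable of rank $m_1$, degree $e$ and slope $u_1>2g-2-\mu$. Let $\tF$ be a bundle of rank $n-m_1$ and degree $e$ with $\mu^+(\tF)\le\mu$. If \eqref{eq:key} holds, then $\tF$ has an HN factor $A$ of slope $t<\mu$ such that
\begin{equation}\label{eq:factor0}
h^0(G\otimes A)\ge\frac{\chi(G\otimes E)}{n}\Bigl(\rk A+\frac{\deg A}{u}\Bigr).
\end{equation}
Equivalently,
\begin{equation}\label{eq:factor1}
\frac{h^1(G\otimes A)}{\rk(G\otimes A)}\ge\frac{(g-1+u-u_1)(\mu-t)}{\mu+u}.
\end{equation}
In particular, $H^1(G\otimes A)\ne0$.
\end{Lem}

\begin{proof}
The two inequalities are equivalent by Riemann--Roch, since $n/r=(\mu+u)/u$. A factor of slope $\mu$ gives equality in both. Suppose that every factor of smaller slope violates \eqref{eq:factor0}. Summing, and using $\chi(G\otimes E)>0$, we get
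\[
h^0(G\otimes\tF)\le\frac{\chi(G\otimes E)}{n}\Bigl(n-m_1+\frac eu\Bigr)\le\chi(G\otimes E).
\]
The first inequality is strict unless $\mu(\tF)=\mu$. In that case the second is strict, because $n-m_1+e/u=e/\mu+e/u=ne/d<n$. This contradicts \eqref{eq:key}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:direct}}

We first set aside the case $g=3$, $(d,n)=(6r,4r)$. Here $V=H^0(E)$ and $\mu=2g$. A general $E$ is stable, and $\Hom(\omega_C,E)=0$ because $\chi(\omega_C^\vee\otimes E)=0$. On a non-hyperelliptic curve, a stable bundle of slope $2g$ not containing $\omega_C$ has stable evaluation kernel \cite[Theorem~1.2]{But94}. So the theorem holds in this case, by Proposition~\ref{prop:irreducible}.

In the other cases, suppose that good systems are not dense. By Corollary~\ref{cor:kernel}, Lemmas~\ref{lem:deform} and~\ref{lem:factor} apply. They give a stable system $T$, a leading subbundle and a factor $A$ of slope $t\ge0$.

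\medskip
\noindent\emph{Step 1. We have $u_1<\nu_g$.} Otherwise $u\ge\nu_g$, so $\mu>2g-2$. The bundle $X=\omega_C\otimes(G\otimes A)^\vee$ is semistable and has a nonzero section. Its slope $s=2g-2-u_1-t$ therefore lies in $[0,2g-2-\nu_g]$. The right-hand side of \eqref{eq:factor1} is increasing in $u$ and strictly increasing in $\mu$. Replacing these by $u_1$ and $2g-2$, and then using $u_1\ge\nu_g\ge2(g-1)/(g-2)$, we obtain
\[
\frac{h^0(X)}{\rk X}>\frac{(g-1)(s+u_1)}{2g-2+u_1}\ge1+\frac{g-2}{2g-2}\,s.
\]
For $g\ge5$, the last expression is at least $\gamma(s)$ at $s=0$ and at $s=\mu_g$, hence on the whole interval. For $g=4$ it is $1+s/3$ with $s\le3$, and for $g=3$ we have $s=0$. In each case this contradicts Proposition~\ref{prop:gamma} or \eqref{eq:clifford}.

\medskip
Thus $u_1\in I_g$. Corollary~\ref{cor:kernel}, applied to $[\cO_C\otimes W^\vee\to G]$, gives $\mu^-(F)+u_1>2g-2$. So $A$ is not a factor of $F$. It is therefore trivial, and \eqref{eq:factor0} becomes
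\begin{equation}\label{eq:many}
n\,h^0(G)\ge\chi(G\otimes E).
\end{equation}

\medskip
\noindent\emph{Step 2. The case $u<g-1$.} Consider
\[
T_1=\bigl[\cO_C\otimes H^0(G)^\vee\to F'\bigr],\qquad F'=\bigl(\cO_C\otimes H^0(G)^\vee\bigr)/N.
\]
The surjection $H^0(G)^\vee\to W$ induces a morphism $T_1\to T$, and $F'$ is an extension of $F$ by a trivial bundle. Put $a=\rk F'$. By Lemma~\ref{lem:leading}, $ad-re\ge0$ and $m_1d-me\ge0$. Formula \eqref{eq:ext} gives
\begin{align*}
\chi(T_1,T)&=n\,h^0(G)-\chi(G\otimes E),\\
\chi(T,T_1)-\chi(T_1,T)&=(ad-re)\Bigl(\frac{g-1}{u}-1\Bigr)+(m_1d-me)\Bigl(1-\frac{g-1}{\mu}\Bigr).
\end{align*}
The first line is nonnegative by \eqref{eq:many}. Since $u<g-1<\mu$, the second is positive unless $ad=re$ and $m_1d=me$. In that case $F'=F$ has slope $\mu$, so $F\to E$ is injective by Lemma~\ref{lem:leading}(b). Then $T_1$ is a proper subsystem violating \eqref{eq:stable}. Hence $\chi(T,T_1)>0$.

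Corollary~\ref{cor:kernel}, applied to $[\cO_C\otimes H^0(G)\to G]$, gives $\mu^-(F')>2g-2+\mu^+(M_T)$. So $\Ext^2(T,T_1)=0$ by \eqref{eq:ext}, and there is a nonzero morphism $T\to T_1$. Its composite with $T_1\to T$ is a scalar, because $T$ is stable. If the scalar is nonzero, then $E$ is a direct summand of the generated bundle $F'$, contradicting $e<d$. If it is zero, then $E$ maps nontrivially to $\ker(F'\to E)$. This is also impossible, since that kernel has no positive HN slope.

\medskip
\noindent\emph{Step 3. The case $u\ge g-1$.} Here $\mu>2g-2$, because $\nu_g\le g-1$ for $g\ge5$ and $\mu_g=2g-2$ for $g\le4$. Thus $n\le d-r(g-1)$. With $y=n/r$ and $\mu=u(y-1)$, this says
\[
y\ge y_0:=\frac{u+g-1}{u-1}.
\]
Put $\lambda=h^0(G)/m_1$. By Proposition~\ref{prop:gamma}, $\lambda\le1+u_1^2/q<1+u/2\le u$. Dividing \eqref{eq:many} by $m_1r$ gives
\[
0\ge y(u-\lambda)+u_1-u-g+1\ge u_1-y_0(\lambda-1)\ge u_1\Bigl(1-\frac{y_0u_1}{q}\Bigr).
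\]
For $g\ge4$ this is impossible, as $y_0\le g-1$ and $u_1<4$.

Let $g=3$. If $u\ge4$, then $y_0\le2$ and we conclude in the same way. If $2\le u<4$, then $y_0u_1\le u(u+2)/(u-1)\le8$, with equality only for $u=2$. All the inequalities above must then be equalities, so $y=4$ and $\mu=6$. This is the case we set aside. \qed

\section{Specialization to bielliptic curves}\label{sec:bielliptic}

In this section we construct good systems with $d\ge2n$.

\begin{Thm}\label{thm:existence}
Let $g\ge3$, $n>r$ and $d\ge2n$. Assume $\mu>\mu_g$ if $g\ge5$. Then a general curve of genus $g$ carries a good system of class $(r,d,n)$.
\end{Thm}

\begin{proof}[Proof of Theorem~\ref{thm-main}(b), assuming Theorem~\ref{thm:existence}]
A general curve is admissible, so Proposition~\ref{prop:irreducible} applies. If $d\le2n$, then $u\le2\mu/(\mu-2)<\nu_g$ and we use Theorem~\ref{thm:direct}. If $d>2n$, the good systems form a nonempty open subset by Theorem~\ref{thm:existence}. It is dense by irreducibility.
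\end{proof}

\subsection{Elliptic curves and their double covers}

Fix an elliptic curve $Y$. By Atiyah's classification, a general bundle on $Y$ is a direct sum of pairwise non-isomorphic stable bundles of the same slope. The following lemma is standard; compare \cite{LNell}.

\begin{Lem}\label{lem:elliptic}
Let $r<n\le d_0$. Systems of class $(r,d_0,n)$ on $Y$ with $H^1(E)=0$ form an irreducible family. Its general member is generated, and both $E$ and $M_T^\vee$ are general bundles.
\end{Lem}

\begin{proof}
The family is a Grassmann bundle over an irreducible stack. A semistable bundle of slope greater than $1$ is generated, and $r+1$ general sections generate it. On $Y$, the vanishing of $H^1(E)$ is equivalent to that of $H^0(E^\vee)$. Hence $T\mapsto[\cO_Y\otimes V^\vee\to M_T^\vee]$ identifies the generated loci for the classes $(r,d_0,n)$ and $(n-r,d_0,n)$. The last assertion follows.
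\end{proof}

Let $L$ be a line bundle of degree $g-1$ on $Y$, and let $\pi\colon C\to Y$ be the double cover defined by a reduced divisor in $|L^2|$. Then $C$ has genus $g$, and $\pi_*\cO_C=\cO_Y\oplus L^{-1}$.

\begin{Lem}\label{lem:descent}
Let $X$ be semistable on $Y$. A subbundle $A\subset\pi^*X$ with $\deg A>\mu(\pi^*X)\rk A-(g-1)$ is the pull-back of a subbundle of $X$.
\end{Lem}

\begin{proof}
Let $A'$ be the image of $A$ under the covering involution. We must show that $\psi\colon A\to\pi^*X/A'$ is zero. It vanishes at the $2g-2$ ramification points. If it is nonzero, the saturation $B$ of $A+A'$ therefore satisfies
\[
\deg(A\cap A')+\deg B\ge2\deg A+2g-2.
\]
By semistability of $\pi^*X$, the left-hand side is at most $2\mu(\pi^*X)\rk A$. This contradicts the hypothesis.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:existence}}

Write $d=2d_0+\epsilon$ with $\epsilon\in\{0,1\}$, and put $u_0=d_0/m$. Since $d_0\ge n$ and $m\le d/2-r$, we have $u_0>1$ and
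\begin{equation}\label{eq:threshold}
\mu+2u_0\ge\mu+2+\frac{2r}{m}\ge\frac{\mu^2}{\mu-2}>2g-2.
\end{equation}
The last inequality is $\mu^2-(2g-2)\mu+q>0$. It holds for all $\mu$ if $g\le4$, and for $\mu>\mu_g$ if $g\ge5$.

\medskip
\noindent\emph{Step 1. A special system.} Choose a general sequence
\[
0\to D_0^\vee\to\cO_Y\otimes V\to E_0\to0
\]
of class $(r,d_0,n)$ as in Lemma~\ref{lem:elliptic}. Then choose $L$ general. If $\epsilon=0$, put $E=\pi^*E_0$.

If $\epsilon=1$, choose an inclusion $E_0\subset E_0'$ of colength one with $E_0'$ semistable. This is possible because such inclusions form an irreducible stack mapping onto both stacks of bundles. Choose a bundle $E$ with $\pi^*E_0\subsetneq E\subsetneq\pi^*E_0'$. We check that $E$ is semistable. If a subbundle $A\subset E$ had slope greater than $\mu$, then $A\cap\pi^*E_0=\pi^*A_0$ by Lemma~\ref{lem:descent}. Let $A_0'$ be the saturation of $A_0$ in $E_0'$. We would get
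\[
\deg A\le\min\{2\deg A_0+1,\,2\deg A_0'\}=\deg A_0+\deg A_0'\le\mu\rk A,
\]
a contradiction.

Put $T=[\cO_C\otimes V\to E]$. The sheaf $\cD_T=\operatorname{coker}(E^\vee\to\cO_C\otimes V^\vee)$ has torsion of length $\epsilon$ and torsion-free quotient $M_T^\vee=\pi^*D_0$. By \eqref{eq:threshold}, $T$ satisfies \eqref{eq:negative}. The sheaves $\cD_{T'}$ form a flat family for $T'$ near $T$, so \eqref{eq:negative} and the semistability of the bundle hold on a smooth irreducible neighbourhood $\cS$ of $T$.

It suffices to find a good system $T'\in\cS$. Indeed, $H^1(M_{T'}^\vee\otimes E')=0$, so the corresponding map from $C$ to the Grassmannian deforms to all nearby curves, and goodness is open.

\medskip
\noindent\emph{Step 2. The limit of a leading subbundle.} Suppose that $\cS$ has no good member. We apply Lemma~\ref{lem:deform}, properness of the relative Quot scheme and semicontinuity. They give a quotient sheaf $\cD_T\to G$, of rank $m_1>0$ and degree $e$, satisfying \eqref{eq:key} with $\tF=\ker(\cO_C\otimes V^\vee\to G)^\vee$.

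The torsion-free quotient of $G$ has degree at least $2u_0m_1$. By \eqref{eq:key}, $e-2u_0m_1\le\epsilon m_1/m$, and this difference is less than $1$ because $e<d$. Thus $G$ is locally free. Lemma~\ref{lem:descent}, applied to the kernel of $\pi^*D_0\to G$, shows that $G=\pi^*G_0$ for a quotient bundle $G_0$ of $D_0$. Hence $\tF=\pi^*F_0$, where $F_0=(\cO_Y\otimes V)/G_0^\vee$ fits into
\begin{equation}\label{eq:F0}
0\to B_0\to F_0\to E_0\to0,\qquad B_0=D_0^\vee/G_0^\vee.
\end{equation}
Put $e_0=\deg G_0$ and $s=me_0-m_1d_0$. Then
\begin{equation}\label{eq:segre}
0\le s\le\epsilon m_1/2.
\end{equation}

\medskip
\noindent\emph{Step 3. Even degree.} Here $s=0$, so $G_0$ is one of the finitely many direct summands of $D_0$, and $u_1=u$. The HN factors of $\tF$ are the pull-backs $A=\pi^*A_0$ of those of $F_0$, and they have slopes $t\in[0,\mu]$. As $L$ is general, each of the finitely many semistable bundles $G_0\otimes A_0\otimes L^{-1}$ has $h^0\cdot h^1=0$. Therefore, for $t<\mu$,
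\[
\frac{h^1(G\otimes A)}{\rk(G\otimes A)}=\max\Bigl\{0,\ g-1-\frac{u+t}{2}\Bigr\}<(g-1)\Bigl(1-\frac{u+t}{\mu+u}\Bigr),
\]
where we used \eqref{eq:threshold}. This contradicts Lemma~\ref{lem:factor}.

\medskip
\noindent\emph{Step 4. Odd degree.} Semistability of $D_0$ and $s/m\le1/2$ give
\[
\mu^+(G_0)\le u_0+\tfrac12,\qquad\mu^+(B_0)\le-u_0+\tfrac12<0.
\]
So $H^0(G_0\otimes B_0\otimes L^{-1})=0$, and \eqref{eq:F0} yields
\begin{equation}\label{eq:anti}
h^0(G_0\otimes F_0\otimes L^{-1})\le h^0(G_0\otimes E_0\otimes L^{-1})=\chi(G_0\otimes E_0\otimes L^{-1})+h.
\end{equation}
Here $h=\dim\Hom(G_0,X)$ and $X=E_0^\vee\otimes L$. All HN slopes of $G_0\otimes F_0$ are positive, so
\[
h^0(G_0\otimes F_0)=ne_0=\chi(G_0\otimes E_0)+s.
\]
Adding these gives $h^0(G\otimes\tF)\le\chi(G\otimes\pi^*E_0)+s+h$. Since $\chi(G\otimes E)=\chi(G\otimes\pi^*E_0)+m_1$, we deduce from \eqref{eq:key} that
\begin{equation}\label{eq:sh}
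s+h\ge m_1.
\end{equation}
If equality holds here, then it holds in \eqref{eq:anti}.

By \eqref{eq:segre} and \eqref{eq:sh}, $h>0$, so $\Hom(D_0,X)\ne0$. As $L$ is general, the slope $w=g-1-d_0/r$ of $X$ must be strictly greater than $u_0$. Thus $g-1>d_0/r+d_0/m\ge n^2/(rm)\ge4$, and $g\ge6$. Using \eqref{eq:threshold} and $\mu>\mu_g=2g-2-\nu_g$, we find
\begin{equation}\label{eq:w}
r(w-u_0)<\frac12,\qquad 2<2w<\nu_g+\frac1r.
\end{equation}
Since $\nu_g\le\nu_6=5-\sqrt5$, we have $1<w<2$. The stable summands of $X$, which are pairwise non-isomorphic, therefore have a common rank $r'\ge2$.

Let $G_i$ be an HN factor of $G_0$. Its slope is at least $u_0$, and
\[
\dim\Hom(G_i,X)\ \begin{cases}
=r\bigl(w-\mu(G_i)\bigr)\rk G_i<\frac12\rk G_i,&\mu(G_i)<w,\\
\le\frac1{r'}\rk G_i,&\mu(G_i)=w,\\
=0,&\mu(G_i)>w.
\end{cases}
\]
Hence $h\le m_1/2$, and \eqref{eq:segre} and \eqref{eq:sh} force $h=s=m_1/2$. It follows that $r'=2$, that $G_0$ is semistable of slope $w=3/2$, and that $u=e/m_1=3$. So $r$ is even and $3m=d=(2g-5)r+1$. If $r\ge4$, then \eqref{eq:w} forces $(g,r)=(6,4)$, giving the impossible equation $3m=29$. Thus $r=2$ and $E_0$ is stable.

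Equality in \eqref{eq:anti} now gives $H^0(G_0\otimes F_0\otimes L^{-1})\ne0$, so $\mu^+(F_0)\ge\mu(E_0)$. A stable subbundle of maximal slope in $F_0$ then maps isomorphically onto $E_0$, and \eqref{eq:F0} splits. But $F_0$ is generated and $B_0$ has negative HN slopes, so $B_0=0$. This means $G_0=D_0$ and $s=0$, contradicting $s=m_1/2$. \qed

\section{General bundles of arbitrary slope}\label{sec:general}

We now prove Theorem~\ref{thm-main}(a). Call a system \emph{nonspecial} if $H^1(E)=0$. For $n\le d-r(g-1)$, nonspecial systems on curves of genus $g\ge2$ form a stack which is smooth over $\mathcal M_g$ with irreducible fibres. It is therefore enough to find one generated nonspecial system with stable kernel on one smooth curve.

Put $p=\lceil n/r\rceil$. We say that a collection of maps $V\to Q_i$, $1\le i\le p$, with $\dim V=n$ and $\dim Q_i=r$, is in \emph{general position} if $V\to\bigoplus_iQ_i$ is injective and $V\to\bigoplus_{i\ne j}Q_i$ is surjective for each $j$.

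\begin{Lem}\label{lem:position}
\begin{enumerate}
\item[(a)] Any two collections in general position are isomorphic.
\item[(b)] Let $x_1,\dots,x_p$ be distinct points on a smooth curve of genus $g\ge1$. For a general nonspecial system, the maps $V\to E_{x_i}$ are in general position.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $Z=(\bigoplus_iQ_i)/V$. General position implies that each $Q_j\to Z$ is surjective. Given a second collection, choose an isomorphism $Z\cong Z'$ and lift it to isomorphisms $Q_j\cong Q_j'$. Their sum carries $V$ onto $V'$, which proves (a).

For any subset $\Delta$ of the points, $E(-\Delta)$ is a general bundle, so it has $h^0\cdot h^1=0$. Thus $H^0(E)\to E|_\Delta$ has maximal rank, and so does its restriction to a general subspace $V$. Since $(p-1)r<n\le pr$, this proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(a)]
We use induction on $g$. Note that $\mu\ge n/r+g-1>g$.

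\medskip
\noindent\emph{Step 1. Initial cases.} If $\mu>\mu_g$, we apply Theorem~\ref{thm-main}(b). This covers $g=5$. It also covers $g\ge6$ with $n>r(g-3)$, since then $\mu>2g-4$.

If $g\in\{3,4\}$ and $\mu\le2g-2$, then $n\le d-r(g-1)\le d/2$, so a good system exists by Theorem~\ref{thm:existence}. As $\mu\in I_g$, the moduli space is irreducible, and a general nonspecial system is good.

\medskip
\noindent\emph{Step 2. Attaching an elliptic curve.} We may now assume $p\le g-3$. Put $g_1=g-p\ge3$ and $d_1=d-n$. Then
\[
d_1-r(g_1-1)=\bigl(d-r(g-1)-n\bigr)+pr\ge pr\ge n.
\]
Let $C_1$ be a general curve of genus $g_1$, and let $\Gamma\subset C_1$ be a set of $p$ points. By induction, a general nonspecial system $[\cO_{C_1}\otimes V\to E_1]$ of class $(r,d_1,n)$ is good. The displayed inequality also gives $H^1(E_1(-\Gamma))=0$.

On an elliptic curve $Y$ with $p$ marked points, take a general nonspecial system $[\cO_Y\otimes V\to E_2]$ of class $(r,n,n)$. It is generated with semistable kernel by Lemma~\ref{lem:elliptic}. By Lemma~\ref{lem:position}, the two systems glue to a surjection $\cO_X\otimes V\to E$ on the nodal curve $X=C_1\cup_\Gamma Y$. This curve has arithmetic genus $g$, and $E$ has degree $d$. The sequence
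\[
0\to E_1(-\Gamma)\to E\to E_2\to0
\]
shows that $H^1(X,E)=0$.

Choose a smoothing of $X$ over $\mathbb C[[t]]$. The bundle $E$ extends because $H^2$ vanishes on $X$, and its sections extend because $H^1(X,E)=0$. On the geometric generic fibre we obtain a generated nonspecial system of class $(r,d,n)$.

\medskip
\noindent\emph{Step 3. Stability of the kernel.} Let $Q$ be a quotient bundle of its kernel, of rank $k$ with $0<k<m$. After a finite base change, $Q$ has a flat limit $Q_0$ on $X$, which has rank $k$ on both components. Let $Q_1$ and $Q_2$ be the restrictions of $Q_0$ to $C_1$ and $Y$, modulo torsion. The map $Q_0\to Q_1\oplus Q_2$ has kernel of finite length. Its image contains $Q_1(-\Gamma)$ and maps onto $Q_2$, so its cokernel has length at most $kp$. Comparing Euler characteristics gives
\[
\deg Q\ge\deg Q_1+\deg Q_2>-\frac{kd_1}{m}-\frac{kn}{m}=-\frac{kd}{m}.
\]
The strict inequality holds because the kernel is stable on $C_1$ and semistable on $Y$. Hence the kernel on the generic fibre is stable.
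\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bundles}]
With $r=n-R$, the hypothesis reads $0<r<n\le d-r(g-1)$. Let $T$ be a system given by Theorem~\ref{thm-main}(a). Then $M_T^\vee$ is stable of rank $R$ and degree $d$, and it is generated by $V^\vee$. This space injects into $H^0(M_T^\vee)$ because $H^0(E^\vee)=0$.
\end{proof}

\section{Sharpness in low genus}\label{sec:sharp}

All our examples come from one observation.

\begin{Lem}\label{lem:test}
Let $T\in M_\infty(r,d,n)$ with $n>r$, and let $G$ be semistable of slope $\sigma$ with
\[
H^1(G\otimes E)=0,\qquad n\,h^0(G)>\chi(G\otimes E).
\]
If $\sigma<u$, or if $\sigma=u$ and $\rk G<m$, then no system near $T$ is good.
\end{Lem}

\begin{proof}
For $T'$ near $T$ we still have $H^1(G\otimes E')=0$, so $V'\otimes H^0(G)\to H^0(G\otimes E')$ is not injective. This gives a nonzero map $G^\vee\to M_{T'}$. No such map exists if $M_{T'}$ is stable of rank $m$ and slope $-u$.
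\end{proof}

On an admissible curve of genus $g\ge5$, call a semistable bundle $G$ of slope $\sigma>0$ \emph{extremal} if $h^0(G)=\gamma(\sigma)\rk G$. Write $M_G$ for the kernel of its complete evaluation map. Then $\rk M_G\ge h^0(G)-\rk G$ and $\deg M_G\ge-\deg G$. Comparing with Corollary~\ref{cor:kernel}, we see that $G$ is generated and that $M_G$ is semistable of slope $-\sigma/(\gamma(\sigma)-1)$. By the symmetries of $\gamma$, the bundle $M_G^\vee$ is again extremal, and so is $\omega_C\otimes G^\vee$ if $\sigma<2g-2$.

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
We verify the hypotheses of Lemma~\ref{lem:test} in each genus.

\medskip
\textbf{Case $g=3,4$.} For $0<k\le\delta<r$, there is a stable bundle $D$ of rank $r$ and degree $\delta$ with $h^0(D)\ge k$ \cite{BGN}. Then $E=\omega_C\otimes D^\vee$ underlies a stable system of class
\[
\bigl(r,\ (2g-2)r-\delta,\ (g-1)r-\delta+k\bigr).
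\]
For $g=3$, take $(\delta,k)=(10,7)$ and $G=\omega_C$. Then $n\,h^0(G)=6r-9$, $\chi(G\otimes E)=6r-10$ and $u>4$. For $g=4$, take $(\delta,k)=(5,3)$ and let $G$ be a trigonal line bundle. Then $n\,h^0(G)=6r-4$, $\chi(G\otimes E)=6r-5$ and $u>3$. In both cases $\mu(G\otimes E)>2g-2$, and $d/r\to2g-2$ as $r\to\infty$.

\medskip
\textbf{Case $g=5$.} Start from $\omega_C$ and iterate $G\mapsto\omega_C\otimes M_G$, which acts on slopes by $\sigma\mapsto8-16/\sigma$. This gives extremal bundles of slope $\sigma=4+4/j$ for every $j\ge1$. Their Jordan--H\"older factors are also extremal, so we may take $G$ stable. Put $\rho=\rk G$ and $k=h^0(G)$.

The traceless elements of $H^0(G)\otimes H^0(G)^\vee$ define a system on $G\otimes H^0(G)^\vee$. It is stable, since the trace is nonzero on $H^0(G)\otimes Z$ for every nonzero $Z\subset H^0(G)^\vee$. As $\sigma>\mu_5$, Theorem~\ref{thm-main}(b) gives a good system $T'$ of the same class. Its dual span $T=[\cO_C\otimes V'^\vee\to M_{T'}^\vee]$ is stable of class
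\[
(r,d,n)=(k^2-k\rho-1,\ k\rho\sigma,\ k^2-1).
\]
We have $u=\sigma$, $m=k\rho>\rho$ and $\mu>16/\sigma$. Hence $\mu+\sigma>8$ and $H^1(G\otimes E)=0$. Moreover,
\[
nk-\chi(G\otimes E)=k(c-1)+\rho(\sigma-4),\qquad c=k^2-k\rho\sigma+4\rho(k-\rho).
\]
Since $k=\rho(1+\sigma^2/16)$, the integer $c$ equals $(k-\rho\sigma/2)^2>0$. So Lemma~\ref{lem:test} applies, and $16/\sigma\to4$ as $j\to\infty$.

\medskip
\textbf{Case $g=6$.} Write $\nu=\nu_6=5-\sqrt5$. A pencil of degree $4$ is extremal. Iterating $G\mapsto M_{\omega_C\otimes G^\vee}^\vee$ acts on slopes by $\sigma\mapsto2(10-\sigma)/(8-\sigma)$. It gives extremal bundles $G$, with $h^0(G)=\frac12\deg G$, whose slopes $4,3,\frac{14}5,\dots$ decrease to $\nu$.

Take $\sigma$ close to $\nu$. Since $\nu$ is irrational, there are integers $r,k$ with
\[
0.56<r(\sigma-\nu)<0.63,\qquad 0<z:=\tfrac12r\nu-k<0.1.
\]
The class $(k-r,2k+1,k)$ has slope greater than $2\nu/(\nu-2)=\mu_6$. By Theorem~\ref{thm:existence}, it contains a good system $T'$. The bundle $D=M_{T'}^\vee$ is stable of rank $r$ and degree $2k+1$, and its slope lies in $(\nu,\mu_6)$. Proposition~\ref{prop:gamma} gives $h^0(D)=k$. Hence $M_D=E'^\vee$ is semistable of slope less than $-\mu_6$.

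Since $M_G$ is semistable of slope greater than $-\mu_6$, every map $G\to D$ induces the zero map $M_G\to M_D$. It therefore lifts to $\cO_C\otimes H^0(D)$, and so it vanishes. Put $E=\omega_C\otimes D^\vee$. Then $H^1(G\otimes E)=0$, and the complete system of $E$ has class $(r,\,10r-2k-1,\,5r-k-1)$. The other hypotheses of Lemma~\ref{lem:test} hold if
\[
\sigma_-:=\frac{2(5r-2k-1)}{3r-k-1}<\sigma<u=\frac{10r-2k-1}{4r-k-1}.
\]
As $\sigma\to\nu$ we have $r\to\infty$, and
\begin{align*}
r(\sigma_--\nu)&=\frac{\nu-2+(4-\nu)z}{3-\nu/2}+o(1)<0.55,\\
r(u-\nu)&=\frac{\nu-1-(\nu-2)z}{4-\nu/2}+o(1)>0.64.
\end{align*}
So both inequalities hold. Finally, $\mu(E)\to10-\nu=\mu_6$.
\end{proof}

\begin{Rem}\label{rem:gonal}
Lemma~\ref{lem:test} also shows that Theorem~\ref{thm-every} needs a hypothesis on the curve. On a hyperelliptic curve, apply it to the class $(1,2g,g+1)$ and the pencil of degree $2$. On a trigonal curve of genus $g\ge5$, apply it to the class $\bigl(r,\,3(g-2)r-3,\,(g-1)r-1\bigr)$ with $r\gg0$ and the pencil of degree $3$. Smooth plane quintics are the only curves of genus $g\ge3$ that we leave undecided in the range $d/r>2g-2$.
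\end{Rem}

\begin{thebibliography}{BMNO19}

\bibitem[Bal98]{Bal} E.~Ballico, \emph{Brill--Noether theory for vector bundles on projective curves}, Math. Proc. Cambridge Philos. Soc. \textbf{124} (1998).

\bibitem[BBN15]{BBN} U.~N. Bhosle, L.~Brambila-Paz and P.~E. Newstead, \emph{On linear series and a conjecture of D.~C. Butler}, Internat. J. Math. \textbf{26} (2015).

\bibitem[BGMN03]{BGMN} S.~B. Bradlow, O.~Garc\'ia-Prada, V.~Mu\~noz and P.~E. Newstead, \emph{Coherent systems and Brill--Noether theory}, Internat. J. Math. \textbf{14} (2003).

\bibitem[BGN97]{BGN} L.~Brambila-Paz, I.~Grzegorczyk and P.~E. Newstead, \emph{Geography of Brill--Noether loci for small slopes}, J. Algebraic Geom. \textbf{6} (1997).

\bibitem[BMNO19]{BMNO} L.~Brambila-Paz, O.~Mata-Guti\'errez, P.~E. Newstead and A.~Ortega, \emph{Generated coherent systems and a conjecture of D.~C. Butler}, Internat. J. Math. \textbf{30} (2019).

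\bibitem[BN26]{BN} L.~Brambila-Paz and P.~E. Newstead, \emph{New examples of twisted Brill--Noether loci II}, arXiv:2601.11855.

\bibitem[But94]{But94} D.~C. Butler, \emph{Normal generation of vector bundles over a curve}, J. Differential Geom. \textbf{39} (1994).

\bibitem[But97]{But97} D.~C. Butler, \emph{Birational maps of moduli of Brill--Noether pairs}, arXiv:alg-geom/9705009.

\bibitem[CH24]{CH} A.~Castorena and G.~H. Hitching, \emph{On $\alpha$-stability and linear stability of generated coherent systems}, arXiv:2409.12794.

\bibitem[ER09]{ER} J.~Engel and M.~Reineke, \emph{Smooth models of quiver moduli}, Math. Z. \textbf{262} (2009).

\bibitem[FaL25]{FL} G.~Farkas and E.~Larson, \emph{The minimal resolution property for points on general curves}, Ann. Sci. \'Ec. Norm. Sup\'er. (2025).

\bibitem[FeL21]{FLi} S.~Feyzbakhsh and C.~Li, \emph{Higher rank Clifford indices of curves on a K3 surface}, Selecta Math. \textbf{27} (2021).

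\bibitem[FNO26]{FNO} S.~Feyzbakhsh, A.~Novik and A.~Ortega, \emph{Butler's conjecture for K3 curves}, arXiv:2611.08333.

\bibitem[Ful98]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[He98]{He} M.~He, \emph{Espaces de modules de syst\`emes coh\'erents}, Internat. J. Math. \textbf{9} (1998).

\bibitem[KLS06]{KLS} D.~Kaledin, M.~Lehn and C.~Sorger, \emph{Singular symplectic moduli spaces}, Invent. Math. \textbf{164} (2006).

\bibitem[KN95]{KN} A.~D. King and P.~E. Newstead, \emph{Moduli of Brill--Noether pairs on algebraic curves}, Internat. J. Math. \textbf{6} (1995).

\bibitem[LN05]{LNell} H.~Lange and P.~E. Newstead, \emph{Coherent systems on elliptic curves}, Internat. J. Math. \textbf{16} (2005).

\bibitem[LN08]{LN} H.~Lange and P.~E. Newstead, \emph{Clifford indices for vector bundles on curves}, arXiv:0811.4680.

\bibitem[Laz86]{Laz} R.~Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. \textbf{23} (1986).

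\bibitem[Mer99]{Mer99} V.~Mercat, \emph{Le probl\`eme de Brill--Noether pour des fibr\'es stables de petite pente}, J. Reine Angew. Math. \textbf{506} (1999).

\bibitem[Mer02]{Mer02} V.~Mercat, \emph{Clifford's theorem and higher rank vector bundles}, Internat. J. Math. \textbf{13} (2002).

\bibitem[New22]{New} P.~E. Newstead, \emph{Higher rank Brill--Noether theory and coherent systems: open questions}, Proyecciones \textbf{41} (2022).

\bibitem[Re98]{Re} R.~Re, \emph{Multiplication of sections and Clifford bounds for stable vector bundles on curves}, Comm. Algebra \textbf{26} (1998).

\bibitem[Sch92]{Sch} A.~Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. \textbf{65} (1992).

\end{thebibliography}
\end{document}
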